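\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{bm}

\title{A short proof of a linear bound for sparse Thue inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\begin{abstract}
Let $F(x,y)$ be an irreducible integral binary form of degree $n\geq 3$ with $s+1$ nonzero coefficients. We give a short proof that $|F(x,y)|\leq h$ has $\mathcal{O}(s)$ primitive solutions when $h$ is small in terms of the discriminant of $F$. This contains both main theorems of Akhtari and Bengoechea, who obtained a linear bound for $n\geq s^2$. Sparsity is used only once, through Descartes' rule of signs. For $n\geq 16s$ the same argument gives $\mathcal{O}(sh^{2/n})$ solutions for every $h$. It follows that the factor $s^2$ in the bound of Mueller and Schmidt can be replaced by $s$, as they conjectured.
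\end{abstract}
\maketitle

\section{Introduction and statements of the results}\label{Intro}

Consider a form with integer coefficients, irreducible over $\mathbb{Q}$ and of degree $n\geq 3$, written as a sum of $s+1$ nonzero terms:
\begin{equation}\label{F}
F(x,y)=\sum_{j=0}^s a_j x^{n_j}y^{n-n_j},\qquad 0=n_0<n_1<\dots<n_s=n.
\end{equation}
For a real number $h\geq 1$, Thue \cite{Thu} proved that only finitely many pairs of integers satisfy
\begin{equation}\label{Tin}
1\leq |F(x,y)|\leq h.
\end{equation}
Our subject is the dependence of their number on $s$.

\medskip
\noindent\textbf{Definition of $\mathcal{N}(F,h)$.} A solution $(x,y)\in\mathbb{Z}^2$ of \eqref{Tin} is \emph{primitive} when $x$ and $y$ are coprime. We write $\mathcal{N}(F,h)$ for the number of primitive solutions, counting $(x,y)$ and $(-x,-y)$ separately.
\medskip

We denote the discriminant of $F$ by $D$. All constants implied by $\ll$ and $\mathcal{O}$ are absolute and effective. Akhtari and Bengoechea \cite[Theorem 1.1]{AB} showed that if $n>s$ and
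\begin{equation}\label{hAB}
h<\frac{|D|^{\frac{1}{8(n-1)}}}{(3n^{800\log^2n})^{n/2}(ns)^{2s+n}},
\end{equation}
then
\begin{equation}\label{ABbound}
\mathcal{N}(F,h)\ll
\begin{cases}
s\log s\,\min\Big(1,\dfrac{1}{\log n-\log s}\Big) & \text{if } n<s^2,\\[2mm]
s & \text{if } n\geq s^2.
\end{cases}
\end{equation}
We give a short proof of the following stronger statement.

\begin{thm}\label{main}
Let $F$ be as in \eqref{F}, and suppose that
\begin{equation}\label{hD}
h<\frac{|D|^{\frac{1}{4(n-1)}}}{10^n\, n^{\frac{n}{4(n-1)}}}.
\end{equation}
Then $\mathcal{N}(F,h)\leq 1312\,s$.
\end{thm}

Condition \eqref{hAB} implies \eqref{hD}, since $|D|\geq 1$, $3n^{800\log^2 n}>100$ and $(ns)^{2s+n}>n^{n/(4(n-1))}$. For $s<n<s^2$, the first expression in \eqref{ABbound} is at least $s\log 2$. Thus Theorem \ref{main} gives \eqref{ABbound}. It also contains \cite[Theorem 1.2]{AB}, which is the bound $\mathcal{N}(F,h)\ll\sqrt{ns}$ under \eqref{hD}.

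The order of magnitude $s$ is best possible for every $n$, by a variant of a standard example (see \cite[Section 1.1]{Chu}). For a prime $p$, the form
$$
x^n+p\,y^{n-s+1}\prod_{j=1}^{s-1}(y-jx)
$$
has $s+1$ terms, is irreducible by Eisenstein's criterion, and takes the value $1$ at $(1,0),\dots,(1,s-1)$. Its discriminant is divisible by $p$, so \eqref{hAB} holds with $h=1$ once $p$ is large. In \cite{AB} the first bound in \eqref{ABbound} is printed without the restriction $n<s^2$ under which it is derived. The example shows that it can hold only where it is $\gg s$, and there it follows from Theorem \ref{main}.

For arbitrary $h$, Schmidt \cite{S87} bounded the number of all solutions of \eqref{Tin} by
\begin{equation}\label{Sbound}
\ll (ns)^{1/2}h^{2/n}(1+\log h^{1/n}),
\end{equation}
and Mueller and Schmidt \cite{MS88} bounded it by
\begin{equation}\label{MSbound}
\ll s^2h^{2/n}(1+\log h^{1/n}).
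\end{equation}
They conjectured that \eqref{MSbound} holds with $s$ in place of $s^2$. Saradha and Sharma \cite{SS} lowered the factor $s^2$ under conditions on the exponents or on the coefficients. Bengoechea \cite{Ben} obtained $\ll sh^{2/n}$ for $|D|>(n(n-1))^{8n(n-1)}$, and also extended the method of \cite{AB} to a wider range of $h$. One further paragraph added to our proof gives a result that needs no hypothesis on $D$.

\begin{thm}\label{allh}
Let $F$ be as in \eqref{F}, with $n\geq 16s$. For every $h\geq 1$, the number of integer solutions of \eqref{Tin} is $\ll sh^{2/n}$.
\end{thm}

Using \eqref{Sbound} when $n<16s$, we conclude that $s^2$ may be replaced by $s$ in \eqref{MSbound} for all $F$ and $h$.

The proof of \eqref{ABbound} in \cite{AB} treats small, medium and large solutions by three different arguments. It imports from \cite{MS88} a selection of $\mathcal{O}(s)$ roots (Lemma 7), an approximation result based on the Newton polygon (Lemma 17), and the count of large solutions. It refers to \cite{Sh15} for $n\leq 10s$. We use none of these results. Their place is taken by one elementary inequality, Lemma \ref{key}, which says that cancellation in all but $2s$ of the linear factors of $F$ costs at most $e^n$ in total. With this inequality, a single gap argument reaches the large solutions, and there are no medium ones. The only results we quote in proving Theorems \ref{main} and \ref{allh} are Mahler's discriminant inequality and the Thue--Siegel principle. Neither involves sparsity, and both also underlie the earlier proofs.

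The counting method is due to Bombieri and Schmidt \cite{Bom}. This includes the use of a form of least Mahler measure, the multiplication of gap inequalities over the roots, and the treatment of large solutions. Versions for inequalities appear in \cite{S87, Sh15, AB}, and \cite[Section 3]{Chu} has a formulation for $h=1$ that is close to our Sections \ref{secreduced} and \ref{secsmall}. The bound for the number of roots of a sparse polynomial in a sector is classical, and so is the proof we give of it; see Hayman \cite{Hay} and Khovanskii \cite{Kho}. A different sector bound, depending on the Mahler measure, was applied to large solutions in \cite[Section 3]{SS}. Our contribution is to multiply the sector bounds over the roots, and to use the resulting Lemma \ref{key} as the input to the Bombieri--Schmidt count.

Section \ref{secprelim} collects the general facts we need. In Section \ref{secstrategy} we reduce Theorem \ref{main} to four propositions, which are proved in Sections \ref{secsparse}--\ref{seclarge}. Section \ref{secallh} proves Theorem \ref{allh} and is not needed for Theorem \ref{main}.

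\section{Preliminaries}\label{secprelim}

\subsection{Discriminant, Mahler Measure, and Equivalent Forms}

For a complex polynomial $g(z)=c(z-\gamma_1)\cdots(z-\gamma_m)$ of degree $m\geq 2$, put
$$
D(g)=c^{2m-2}\prod_{j<k}(\gamma_j-\gamma_k)^2,\qquad M(g)=|c|\prod_{k}\max(1,|\gamma_k|).
$$
Mahler's inequality \cite[Theorem 1]{Mah} states that
\begin{equation}\label{mah}
|D(g)|\leq m^m M(g)^{2m-2}.
\end{equation}
We write $f(z)=F(z,1)$, $D=D(f)$ and $M=M(F)=M(f)$. By a \emph{root} we mean a root of $f$. The $n$ roots are distinct and irrational, and their absolute values are at most $M$.

Two forms are \emph{equivalent} if they differ by a substitution in $GL_2(\mathbb{Z})$. Such a substitution preserves irreducibility, $D$ and $\mathcal{N}(F,h)$, though not $s$. We call $F$ \emph{reduced} if no equivalent form has smaller Mahler measure. Every class contains a reduced form, because the coefficients of a form $G$ of degree $n$ are bounded by $2^nM(G)$.

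\subsection{Rational Approximation of the Roots}

We need the inequality of Lewis and Mahler \cite{LM} in the following form, and include the usual proof.

\begin{lemma}\label{LM}
Let $(x,y)$ be a solution of \eqref{Tin} with $y>0$, and let $\alpha$ be a root nearest to $x/y$. Then
$$
\Big|\alpha-\frac xy\Big|\leq \frac{(2\sqrt n)^{n-1}M^{n-2}h}{y^n}.
$$
\end{lemma}

\begin{proof}
Write $f(z)=(z-\alpha)g(z)$. By \eqref{mah},
$$
1\leq |D|=|g(\alpha)|^2|D(g)|\leq |g(\alpha)|^2\,n^{n-1}M^{2n-4}.
$$
Every root $\beta$ satisfies $|\alpha-\beta|\leq 2|x/y-\beta|$, so $|g(\alpha)|\leq 2^{n-1}|g(x/y)|$. The lemma now follows from $|\alpha-x/y|\,|g(x/y)|\leq h/y^n$.
\end{proof}

For $\bm x=(x,y)$ put $|\bm x|=\max(|x|,|y|)$. The next lemma is the Thue--Siegel principle of Bombieri and Mueller \cite{BM}, as formulated in \cite[p.~74]{Bom}; it is restated in \cite[Section 4]{SS}.

\begin{lemma}\label{TS}
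Let $0<a<b<1$, and put
$$
\lambda=\frac{\sqrt{2(n+a^2)}}{1-b},\qquad \delta=\frac{2(b^2-a^2)}{(n+a^2)(n-1)},\qquad B=4\big(Me^{n/2}\big)^{1/a^2}.
$$
Let $\alpha$ be a root. If two fractions $x/y$ and $x'/y'$ in lowest terms satisfy
$$
|\alpha-x/y|<(B|\bm x|)^{-\lambda}\quad\text{and}\quad |\alpha-x'/y'|<(B|\bm x'|)^{-\lambda},
$$
then $\log(B|\bm x'|)\leq\delta^{-1}\log(B|\bm x|)$.
\end{lemma}

We fix $a=1/20$ and $b=1/10$, so that
\begin{equation}\label{TSconst}
\lambda<\frac{10n}{11},\qquad \delta^{-1}<67n^2,\qquad B=4\big(Me^{n/2}\big)^{400}.
\end{equation}
Since $\lambda/n$ decreases with $n$, the first inequality need only be checked at $n=3$.

\section{Strategy, outline and definitions}\label{secstrategy}

Put
$$
Q=10^nhM.
$$

\noindent\textbf{Definition of the weights.} For a root $\alpha$ and an integer point $\bm x=(x,y)$ with $y>0$, let
$$
w_\alpha(\bm x)=\max\Big(1,\frac{1}{2y|x-\alpha y|}\Big).
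$$

\noindent\textbf{Definition of covered solutions.} Let $\bm x=(x,y)$ be a primitive solution with $y>0$. A set $S$ of roots \emph{covers} $\bm x$ if
\begin{equation}\label{cover1}
\prod_{\alpha\in S}w_\alpha(\bm x)\geq Q^{1/6}
\end{equation}
and
\begin{equation}\label{cover2}
|x-\alpha y|\geq 1/n\quad\text{for every root }\alpha\notin S.
\end{equation}
We call $\bm x$ \emph{small} if $y\leq Q^3$, and \emph{large} otherwise.
\medskip

The first two propositions provide covering sets. The other two show that a set $S$ covers only $\mathcal{O}(|S|)$ solutions. Only the first depends on the number of terms of $F$.

\begin{prop}\label{psparse}
If $n\geq 16s$, there is a set of $2s$ roots that covers every primitive solution with $x\neq 0$, $y>0$ and $\max(M,|x|^n,y^n)\geq(10^nh)^2$.
\end{prop}

\begin{prop}\label{preduced}
If $F$ is reduced and $M\geq(10^nh)^2$, the set of all $n$ roots covers every primitive solution with $y>0$.
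\end{prop}

\begin{prop}\label{psmall}
A set $S$ of roots covers at most $19|S|$ small solutions.
\end{prop}

\begin{prop}\label{plarge}
A set $S$ of roots covers at most $22|S|$ large solutions.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{hD} and \eqref{mah}, every form equivalent to $F$ has Mahler measure greater than $(10^nh)^2$. Solutions occur in pairs $\pm\bm x$, and at most four primitive ones have $xy=0$. If $n\geq16s$, Propositions \ref{psparse}, \ref{psmall} and \ref{plarge} give
$$
\mathcal{N}(F,h)\leq 2\cdot 41\cdot 2s+4=164s+4.
$$
If $n<16s$, we apply Propositions \ref{preduced}, \ref{psmall} and \ref{plarge} to a reduced form equivalent to $F$, and obtain $\mathcal{N}(F,h)\leq 82n+4<1312s$.
\end{proof}

\section{Sparse forms, proof of Proposition \ref{psparse}}\label{secsparse}

Let $\alpha_1,\dots,\alpha_n$ be the roots, and let $\theta_k\in[0,\pi/2]$ be the angle between the line $\mathbb{R}\alpha_k$ and the real axis. We number the roots so that $\theta_1\leq\dots\leq\theta_n$.

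\begin{lemma}\label{sector}
For every $k$ we have $\sin\theta_k\geq (k-2s)/n$.
\end{lemma}

\begin{proof}
Take $\theta\in(0,\pi)$ such that $\theta/\pi$ is irrational and the lines $\mathbb{R}e^{\pm i\theta}$ contain no root. As $a_0$ is real,
$$
\operatorname{Im}f(re^{\pm i\theta})=\pm\sum_{j=1}^s a_j\sin(n_j\theta)\,r^{n_j}
$$
is a real polynomial in $r$ with $s$ nonzero terms. By Descartes' rule of signs it has at most $s-1$ positive zeros. These cut each of the rays $\arg z=\pm\theta$ into at most $s$ pieces. On each piece $f$ does not vanish and stays in the closed upper or lower half plane. Hence $\arg f$ changes by at most $\pi s$ along any segment of either ray. Along the arc $|z|=r$, $|\arg z|\leq\theta$, it changes by $2n\theta+o(1)$ as $r\to\infty$.

By the argument principle, the sector $|\arg z|<\theta$ contains at most $s+n\theta/\pi$ roots. The same holds for the opposite sector, as we see from $f(-z)$. Letting $\theta$ decrease to $\theta_k$, we get
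\[
k\leq 2s+2n\theta_k/\pi\leq 2s+n\sin\theta_k.\qedhere
\]
\end{proof}

For the rest of this section let $n\geq 16s$ and $S=\{\alpha_1,\dots,\alpha_{2s}\}$.

\begin{lemma}\label{key}
Every solution of \eqref{Tin} with $x\neq0$ and $y>0$ satisfies \eqref{cover2} and
\begin{equation}\label{keyineq}
\max(M,|x|^n,y^n)\leq e^nh\prod_{\alpha\in S}\Big(1+\frac{|x|}{|x-\alpha y|}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $m_k=\max(|x|,|\alpha_k|y)$. Since $|x|,y\geq1$, the product $|a_s|\,m_1\cdots m_n$ is at least each of $M$, $|a_s||x|^n$ and $|a_0|y^n$. It is therefore at least the left side of \eqref{keyineq}.

The distance from $x$ to the line $\mathbb{R}\alpha_k$ is $|x|\sin\theta_k$, and the distance from $\alpha_ky$ to the real axis is $|\alpha_k|y\sin\theta_k$. So for $k>2s$, Lemma \ref{sector} gives
$$
|x-\alpha_ky|\geq m_k\sin\theta_k\geq \frac{k-2s}{n}\,m_k.
$$
This proves \eqref{cover2}, and also
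$$
\prod_{k>2s}\frac{m_k}{|x-\alpha_ky|}\leq\frac{n^{n-2s}}{(n-2s)!}\leq e^n.
$$
For $k\leq 2s$ we use $m_k\leq|x|+|x-\alpha_ky|$. Altogether,
\[
|a_s|\prod_{k=1}^n m_k=|F(x,y)|\prod_{k=1}^n\frac{m_k}{|x-\alpha_ky|}\leq he^n\prod_{\alpha\in S}\Big(1+\frac{|x|}{|x-\alpha y|}\Big).\qedhere
\]
\end{proof}

Now let $\bm x$ be as in Proposition \ref{psparse}, and put $P=\max(M,|x|^n,y^n)$. Then $10^nh\leq P^{1/2}$ and $Q\leq P^{3/2}$. For each $\alpha\in S$,
$$
1+\frac{|x|}{|x-\alpha y|}\leq 1+2|x|y\,w_\alpha(\bm x)\leq 3P^{2/n}w_\alpha(\bm x).
$$
Since $n\geq16s$, we have $e^n9^s\leq10^n$ and $4s/n\leq1/4$. Thus \eqref{keyineq} gives
$$
P\leq e^n9^sh\,P^{4s/n}\prod_{\alpha\in S}w_\alpha(\bm x)\leq P^{3/4}\prod_{\alpha\in S}w_\alpha(\bm x).
$$
The product of the weights is therefore at least $P^{1/4}\geq Q^{1/6}$, and $S$ covers $\bm x$.\qed

\section{Reduced forms, proof of Proposition \ref{preduced}}\label{secreduced}

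Let $\bm x=(x,y)$ be a primitive solution with $y>0$. Choose integers $x',y'$ with $x'y-xy'=1$ and $0\leq y'<y$. Then $F$ is equivalent to
$$
G(u,v)=F(xu+x'v,\,yu+y'v)=F(x,y)\prod_\alpha(u+\beta_\alpha v),
$$
where the product is over all roots and
$$
\beta_\alpha=\frac{x'-\alpha y'}{x-\alpha y}=\frac{y'}{y}+\frac{1}{y(x-\alpha y)}.
$$
We have $|\beta_\alpha|\leq 1+2w_\alpha(\bm x)\leq 3w_\alpha(\bm x)$. Because $F$ is reduced,
$$
M\leq M(G)\leq 3^nh\prod_\alpha w_\alpha(\bm x)\leq M^{1/2}\prod_\alpha w_\alpha(\bm x).
$$
As $Q\leq M^{3/2}$, this gives \eqref{cover1}. Condition \eqref{cover2} is empty.\qed

\section{Small solutions, proof of Proposition \ref{psmall}}\label{secsmall}

The weights measure the gaps between approximations to a root.

\begin{lemma}\label{gap}
Let $\bm x=(x,y)$ and $\bm x'=(x',y')$ be distinct primitive solutions with $0<y\leq y'$. If $w_\alpha(\bm x)>1$ and $w_\alpha(\bm x')>1$, then $y'/y>w_\alpha(\bm x)$.
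\end{lemma}

\begin{proof}
We have
\[
1\leq|xy'-x'y|\leq y'|x-\alpha y|+y|x'-\alpha y'|<\frac{y'}{2y\,w_\alpha(\bm x)}+\frac12.\qedhere
\]
\end{proof}

Consider the finitely many small solutions covered by $S$. For each $\alpha\in S$, list those with $w_\alpha>1$ in order of increasing $y$. Discard every solution that is last in some list, and call the set of all remaining solutions $\mathfrak{X}$. At most $|S|$ solutions have been discarded.

Fix $\alpha\in S$. A point of $\mathfrak{X}$ either has $w_\alpha=1$ or has a successor in the list of $\alpha$. The ratios in Lemma \ref{gap} telescope along this list, so $\prod_{\bm x\in\mathfrak{X}}w_\alpha(\bm x)\leq Q^3$. Multiplying over $\alpha\in S$ and using \eqref{cover1}, we find
$$
Q^{|\mathfrak{X}|/6}\leq\prod_{\alpha\in S}\prod_{\bm x\in\mathfrak{X}}w_\alpha(\bm x)\leq Q^{3|S|}.
$$
Hence $|\mathfrak{X}|\leq18|S|$, and $S$ covers at most $19|S|$ small solutions.\qed

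\section{Large solutions, proof of Proposition \ref{plarge}}\label{seclarge}

Let $\bm x=(x,y)$ be a large solution covered by $S$, and let $\alpha$ be a root nearest to $x/y$. By Lemma \ref{LM} and $y>Q^3$,
\begin{equation}\label{close}
\Big|\alpha-\frac xy\Big|<\frac{Q^{n-1}}{2y^n},\qquad\text{and so}\qquad w_\alpha(\bm x)>\frac{y^{n-2}}{Q^{n-1}}>1.
\end{equation}
In particular $|x-\alpha y|<1/(2y)<1/n$, so $\alpha\in S$ by \eqref{cover2}. It remains to show that at most $22$ large solutions have a given nearest root $\alpha$.

Suppose that $\bm x_1,\dots,\bm x_{23}$ are distinct such solutions, with $y_1\leq\dots\leq y_{23}$, and put $u_j=y_j/Q^2$. Lemma \ref{gap} and \eqref{close} give $y_{j+1}>(y_j/Q)^{n-1}$. Since $n\geq3$, it follows that
$$
u_1>Q,\qquad u_{j+1}>u_j^{\,n-1}\geq u_j^2.
$$
Thus $u_j>Q^{4096}$ for $j\geq13$. We have $|\bm x_j|\leq(M+1)y_j\leq Q^3u_j$, and $B\leq Q^{400}$ by \eqref{TSconst}. So for $j\geq13$,
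$$
u_j\leq B|\bm x_j|\leq Q^{403}u_j\leq u_j^{11/10}.
$$
For these $j$, \eqref{close} and \eqref{TSconst} yield
$$
\Big|\alpha-\frac{x_j}{y_j}\Big|<u_j^{-n}\leq(B|\bm x_j|)^{-10n/11}<(B|\bm x_j|)^{-\lambda}.
$$
Lemma \ref{TS} therefore applies to $\bm x_{13}$ and $\bm x_{23}$, and
$$
(n-1)^{10}\log u_{13}<\log(B|\bm x_{23}|)\leq 67n^2\log(B|\bm x_{13}|)\leq74n^2\log u_{13}.
$$
This is a contradiction, because $(n-1)^{10}>74n^2$ for all $n\geq3$.\qed

\medskip
The proof of Theorem \ref{main} is now complete.

\section{Arbitrary $h$, proof of Theorem \ref{allh}}\label{secallh}

Let $n\geq16s$ and $T=h^{1/n}\geq1$. By Propositions \ref{psparse}, \ref{psmall} and \ref{plarge}, at most $164s+4$ primitive solutions have $xy=0$ or $|\bm x|\geq100T^2$. There are $\mathcal{O}(T^2)$ integer points with $|\bm x|\leq10T$. To count the other primitive solutions we may change the sign of $\bm x$ and interchange the variables, so it suffices to treat those with
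$$
0<|x|\leq y,\qquad 10T<y<100T^2.
$$
For such a solution, \eqref{keyineq} shows that one of the $2s$ roots $\alpha\in S$ satisfies
$$
1+\frac{y}{|x-\alpha y|}\geq\Big(\frac{y}{eT}\Big)^{n/(2s)}\geq\Big(\frac{y}{eT}\Big)^{8}>2,
$$
whence $|x-\alpha y|\leq2(eT)^8y^{-7}$. Each $y$ thus allows $\ll s(1+T^8y^{-7})$ values of $x$. Summing over $10T<y<100T^2$, we obtain $\mathcal{N}(F,h)\ll sT^2$. Finally, sorting all solutions by $d=\gcd(x,y)$, we see that their number is
$$
\sum_{1\leq d\leq T}\mathcal{N}(F,h/d^n)\ll sT^2\sum_{d\geq1}d^{-2}\ll sh^{2/n}.
$$
This proves Theorem \ref{allh}.\qed

\end{document}
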